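# Joint Edge Universality and Decorrelation for Deformed Wigner Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W$ be an $N\times N$ real symmetric Wigner matrix with four moments, and let $V_1,\dots,V_k$ be deterministic symmetric matrices. We determine all joint limit laws of the largest eigenvalues of the matrices $V_a+W$. The $V_a$ need not commute or be bounded, and the spectral edges need not be regular. We exclude only an outlier regime in which universality can fail, and for Gaussian $W$ we exclude nothing. We prove that the largest eigenvalues are asymptotically independent if and only if an explicit deterministic overlap tends to zero. In the Tracy–Widom regime the limit is a random field indexed by Hilbert space. As an application, a random potential of strength $\lambda$ produces the Tracy–Widom law for one typical realization of $W$ exactly when $\lambda\gg N^{-1/6}$.

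## 1. Introduction

The largest eigenvalue of a real symmetric Wigner matrix $W$ fluctuates on the scale $N^{-2/3}$ according to the Tracy–Widom distribution $F_1$. This was shown for the Gaussian orthogonal ensemble (GOE) in [TW], and under successively weaker hypotheses in [So, TV, EYY, LY].

Lee and Schnelli [LS] proved that the same law governs the largest eigenvalue $\mu_1$ of a deformed matrix $V+W$:
$$\lim_{N\to\infty}\mathbb P\big(\gamma_0N^{2/3}(\mu_1-E_+)\le s\big)=F_1(s).\tag{1.1}$$
In their theorem $V$ is diagonal, the entries of $W$ have all moments, and the edge $E_+$ is regular. It was later extended to non-diagonal $V$ [KY] and to correlated entries [AEKS]. Small Gaussian components are treated in [LaY], and critical finite rank deformations of the GOE in [BV].

These results concern one deformation at a time. Here we keep $W$ fixed and vary $V$. The closest earlier work is the following.

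- Sodin [Sod] constructed the joint edge limit for corners of time-dependent Wigner matrices without deformation.
- Edge decorrelation transitions were found for minors in [BCEHK], and for the Hermitian parts of the rotations $e^{\mathrm i\theta}A$ of a matrix with independent entries in [BC].
- For two deformations of one Wigner matrix, bulk eigenvectors decorrelate [CEHK], and bulk gap statistics are universal conditionally on $W$ [CES].

We prove a joint version of (1.1) that needs no regularity of the edges (Theorems 2.3 and 2.5). We also give a necessary and sufficient condition for asymptotic independence (Theorem 2.4), and we decide when (1.1) holds conditionally on $W$ (Corollary 2.6).

The proof has three parts. For the GOE we expand cumulants in maps on surfaces. The use of high moments is due to Soshnikov [So], and the reduction of maps follows Okounkov [O]; see also [Sod, LZ]. The new point is a Schatten norm bound that is uniform over all deformations. For the necessity of the independence criterion we start from the Gaussian covariance formula in terms of eigenvector overlaps, as in [C], and add an argument that exchanges two eigenvectors. Finally, we prove a Green function comparison theorem that needs no local law for $W$. It uses the interpolation of [KY] and, as in [TV], a cutoff inside the test function.

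Section 2 states the results and Section 3 collects deterministic estimates. Section 4 deduces the results from three propositions, which are proved in Sections 5–8.

## 2. Definition and Main Results

### 2.1. Definition of the model

**Definition 2.1.** A Wigner matrix is a real symmetric matrix $W=N^{-1/2}X$ such that the $X_{ij}$, $i\le j$, are independent and centered, with $\mathbb EX_{ij}^2=1$ for $i<j$. We assume that the variables $X_{ij}^4$, $i<j$, and $X_{ii}^2$ are uniformly integrable over all $i,j,N$. The GOE is the Gaussian case with $\mathbb EX_{ii}^2=2$.

A *deformation* is a real symmetric $N\times N$ matrix $V$, deterministic unless stated otherwise. We write $\|\cdot\|_p$ for the Schatten norm and $\|\cdot\|$ for the operator norm.

### 2.2. The edge of the deformed semicircle law

Let $\zeta$ be the solution of $\operatorname{Tr}(\zeta-V)^{-2}=N$ to the right of the spectrum of $V$. Set
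$$E_+=\zeta+\frac1N\operatorname{Tr}(\zeta-V)^{-1},\qquad R=\frac{(\zeta-V)^{-1}}{\sqrt N},\qquad \sigma=\|R\|_3,\qquad T=\frac R\sigma .$$
Thus $\|R\|_2=\|T\|_3=1$ and $\sigma^3\le\|R\|\le\sigma\le1$. If $\mu_1\ge\mu_2\ge\cdots$ are the eigenvalues of $V+W$, let
$$\chi_j(V)=\sigma^{-1}\sqrt N\,(\mu_j-E_+),\tag{2.1}$$
with $\chi_j=-\infty$ for $j>N$. The factor $\sigma^{-1}\sqrt N$ is exactly the factor $\gamma_0N^{2/3}$ of (1.1).

The *distance* and the *overlap* of two deformations are
$$d(V,V')=\frac{\|R-R'\|_2}{\sqrt{\sigma\sigma'}},\qquad q(V,V')=\frac{\|TT'\|_{3/2}}{1+d(V,V')^2}\in(0,1].\tag{2.2}$$
Fix $k$ and consider $N$-dependent deformations $V_1,\dots,V_k$.

**Assumption 2.2.** Either $W$ is a GOE matrix, or $\|R_a\|\to0$ for every $a$.

We call the edge *regular* if $\|V\|+\|(\zeta-V)^{-1}\|=O(1)$, which is the setting of [LS]. In that case $\|R\|=O(N^{-1/2})$ and $\|T\|=O(N^{-1/3})$. Assumption 2.2 cannot be omitted, since the fluctuations of an isolated outlier can depend on the law of the entries [CDF].

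### 2.3. Main results

Arrays of eigenvalues are regarded as random elements of the compact space $[-\infty,\infty]^{\mathbb N\times k}$.

**Theorem 2.3 (Joint edge universality).** *Let Assumption 2.2 hold, and suppose that the limits*
$$d_{ab}=\lim_{N\to\infty} d(V_a,V_b)\in[0,\infty],\qquad \tau_{a_1\dots a_n}=\lim_{N\to\infty}\operatorname{Tr}T_{a_1}\cdots T_{a_n}\quad(n\ge3)\tag{2.3}$$
*exist. Then $(\chi_j(V_a))_{j\ge1,\,a\le k}$ converges in distribution. The limit law depends only on the numbers (2.3), and its entries with $j=1$ are almost surely finite.*

The traces in (2.3) lie in $[-1,1]$, so these limits always exist along a subsequence. The limit law is characterized by the limit of the cumulant formula (5.2).

Two random objects are *asymptotically independent* if every subsequential limit of their joint law is a product measure.

**Theorem 2.4 (Decorrelation criterion).** *Let Assumption 2.2 hold, and split $\{1,\dots,k\}$ into two sets $\mathcal I$ and $\mathcal J$. The following are equivalent.*

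1. *$q(V_a,V_b)\to0$ for all $a\in\mathcal I$, $b\in\mathcal J$.*
2. *The arrays $(\chi_j(V_a))_{j\ge1,\,a\in\mathcal I}$ and $(\chi_j(V_b))_{j\ge1,\,b\in\mathcal J}$ are asymptotically independent.*
3. *$\chi_1(V_a)$ and $\chi_1(V_b)$ are asymptotically independent for all $a\in\mathcal I$, $b\in\mathcal J$.*

**Theorem 2.5 (Tracy–Widom regime).** *There is a random field $(\mathcal A_j(h))_{j\ge1,\,h\in\ell^2}$ with the following properties. Its law is invariant under the isometries of $\ell^2$. For each $h$, the sequence $(\mathcal A_j(h))_j$ is distributed as the edge limit of the GOE, so $\mathcal A_1(h)$ has law $F_1$. For every Wigner matrix, if $\|T_a\|\to0$ and $d(V_a,V_b)\to\|h_a-h_b\|$ for all $a,b$, then*
$$(\chi_j(V_a))_{j,a}\longrightarrow(\mathcal A_j(h_a))_{j,a}\quad\text{in distribution}.$$
*Moreover, $q(V,V')=(1+d(V,V')^2)^{-1}+o(1)$ whenever $\|T\|,\|T'\|\to0$.*

The case $k=1$ contains (1.1).

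**Corollary 2.6 (Quenched edge universality).** *Let $V$ be random and independent of $W$, with $\|T\|\to0$ in probability. Let $V'$ be an independent copy of $V$. Then*
$$\sup_s\big|\mathbb P(\chi_1(V)\le s\mid W)-F_1(s)\big|\to0\quad\text{in probability}\tag{2.4}$$
*if and only if $d(V,V')\to\infty$ in probability.*

**Remark 2.7.** Suppose that both edges are regular, and let $B$ be the traceless part of $V-V'$. We show in Section 4 that
$$cN^{-1/3}\|B\|_2\le d(V,V')\le CN^{-1/3}\|B\|_2.\tag{2.5}$$
So the two largest eigenvalues are asymptotically independent exactly when $\operatorname{Tr}B^2\gg N^{2/3}$, and $\chi_1(V)-\chi_1(V')\to0$ in probability when $\operatorname{Tr}B^2\ll N^{2/3}$.

In particular, let $V=\lambda\operatorname{diag}(v_i)$, where the $v_i$ are i.i.d. with a fixed bounded nondegenerate law and the edge is regular with probability tending to one. By (2.5) and the law of large numbers, (2.4) holds if and only if $|\lambda|N^{1/6}\to\infty$.

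## 3. Preliminaries

### 3.1. Notations and rescaling

The constants $C,c>0$ do not depend on $N$, and $a\sim b$ means $cb\le a\le Cb$. In Sections 3, 5 and 6 the constants do not depend on the deformations either. For arrays, $\|\cdot\|_p$ is the $\ell^p$ norm. For real vectors $x,y$ we write $A_{xy}=x^{\mathsf T}Ay$.

Except in Section 4, we multiply $V,\zeta,E_+$ by $\sqrt N$ and call the results $V,\zeta,E$. Then
$$H=V+X,\qquad R=(\zeta-V)^{-1},\qquad E=\zeta+\operatorname{Tr}R,$$
and the $\chi_j$ are the eigenvalues of $\widehat H=(H-E)/\sigma$.

We use the following facts on free convolution with a semicircle law [B]. There is a compactly supported measure $\rho_{fc}$ of mass $N$ whose transform $m(z)=\int(z-y)^{-1}\rho_{fc}(dy)$ satisfies
$$m=\operatorname{Tr}M,\qquad M(z)=(z-m(z)-V)^{-1}.$$
The right endpoint of its support is $E$, and $z-m(z)\to\zeta$ as $z\downarrow E$.

Let $\rho$ be the image of $\rho_{fc}$ under $y\mapsto(y-E)/\sigma$. For $z=E+\sigma w$ put
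$$U(w)=\sigma(z-m(z)-\zeta)=\sigma^2w+\int\frac{w}{w-y}\,\frac{\rho(dy)}{|y|},\qquad S(w)=\frac{M(z)}\sigma=\frac T{1+UT}.\tag{3.1}$$

### 3.2. Deterministic estimates

Let $\Sigma=\{w\ne0:|\arg w|\le3\pi/4\}$. For $w\in\Sigma$ write $\kappa=|w|$ and $u=U(\kappa)$.

**Lemma 3.1.** *For $w\in\Sigma$, the argument of $U$ lies between $0$ and $\arg w$, and*
$$w=U^2\operatorname{Tr}\frac{T^3}{1+UT},\qquad |U|\sim u,\qquad \max(\sqrt\kappa,\sigma^2\kappa)\le u\le1+\kappa,\tag{3.2}$$
$$\|S\|\le\frac Cu,\qquad\|S\|_3^3\le\frac{C\kappa}{u^2},\qquad|\partial_wU|\le\frac{Cu}\kappa,\qquad1-\|M\|_2^2\ge\frac{c\sigma^2\kappa}u.\tag{3.3}$$

*Proof.* For $y\le0$, the number $w/(w-y)$ has argument between $0$ and $\arg w$, and modulus comparable to $\kappa/(\kappa+|y|)$. By (3.1), this gives the claim on $\arg U$, as well as $|U|\sim u$ and $u\ge\sigma^2\kappa$.

The identity in (3.2) follows from $\sigma w=U/\sigma+\operatorname{Tr}(M-R)$, $\operatorname{Tr}T^2=\sigma^{-2}$ and $T-S=UTS$. Since $0<T\le1$ and $\operatorname{Tr}T^3=1$, it implies $u^2/(1+u)\le\kappa\le u^2$.

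The first two bounds in (3.3) follow from $|1+Ut|\ge c(1+ut)$ for $t\ge0$. For the other two, set $D=\sigma^2+\int|w-y|^{-2}\rho(dy)$. Then $|\partial_wU|\le D\le Cu/\kappa$ by (3.1). Taking imaginary parts in $m=\operatorname{Tr}M$ gives $1-\|M\|_2^2=\sigma^2/D$. ∎

Given two deformations and two points $w_1,w_2\in\Sigma$, define
$$P_{12}=\frac{1-\operatorname{Tr}M_1M_2}{\sigma_1\sigma_2}=\frac{d(V_1,V_2)^2}2+U_1\operatorname{Tr}T_1S_1S_2+U_2\operatorname{Tr}T_1T_2S_2.\tag{3.4}$$
Since $1-ab\ge\sqrt{(1-a^2)(1-b^2)}$ for $a,b\in[0,1]$, Cauchy–Schwarz and (3.3) give
$$\operatorname{Re}P_{12}\ge c\Big(\frac{\kappa_1\kappa_2}{u_1u_2}\Big)^{1/2}.\tag{3.5}$$

## 4. Proof of Main Results

**Proposition 4.1.** *Let $W$ be a GOE matrix and assume (2.3).*

*(a) The array $(\chi_j(V_a))$ converges to a law that depends only on (2.3).*

*(b) Condition 1 of Theorem 2.4 implies condition 2.*

*(c) The limits of the $\chi_1(V_a)$ are finite.*

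**Proposition 4.2.** *Let $W$ be a GOE matrix. The covariance of $\arctan\chi_1(V)$ and $\arctan\chi_1(V')$ is nonnegative. Its lower limit is positive if $\liminf q(V,V')>0$.*

**Proposition 4.3 (Green function comparison).** *Assume $\|R_a\|\to0$ for all $a$. Let $f_1,\dots,f_k$ be smooth real functions with compactly supported derivatives. Let $F:\mathbb R^k\to\mathbb R$ be smooth and bounded, with bounded derivatives. Then*
$$\mathbb EF\big(\operatorname{Tr}f_1(\widehat H_1),\dots,\operatorname{Tr}f_k(\widehat H_k)\big)$$
*changes by $o(1)$ when $W$ is replaced by a GOE matrix.*

Fix a smooth nonincreasing function $\Theta$ with $\Theta=1$ on $(-\infty,0]$ and $\Theta=0$ on $[1,\infty)$.

*Proof of Theorem 2.3.* If $\mathbf 1_{(s+\epsilon,\infty)}\le f\le\mathbf 1_{(s,\infty)}$, then
$$\mathbf 1(\chi_j\le s)\le\Theta\big(\operatorname{Tr}f(\widehat H)-j+1\big)\le\mathbf 1(\chi_j\le s+\epsilon).$$
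Apply Proposition 4.3 to products of such functions, repeating deformations where necessary. It shows that the array has the same limit as in the GOE case, which is covered by Proposition 4.1. ∎

*Proof of Theorem 2.4.* By passing to subsequences we may assume (2.3). By Theorem 2.3 we may then take $W$ Gaussian. Condition 1 implies 2 by Proposition 4.1, condition 2 contains 3, and 3 implies 1 by Proposition 4.2. ∎

*Proof of Theorem 2.5.* Assumption 2.2 holds because $\|R\|\le\|T\|$. Suppose that $d=d(V,V')$ is bounded and, say, $\sigma\ge\sigma'$. Then
$$\|R-R'\|_3^3\le\|R-R'\|\,\|R-R'\|_2^2\le(\|T\|+\|T'\|)\,d^2\sigma^3=o(\sigma^3).$$
Hence $\|T-T'\|_3\to0$ and $\|TT'\|_{3/2}\to1$. This proves the formula for $q$, which is trivial when $d\to\infty$. It also shows that $\tau_{abc}=1$, while all longer traces in (2.3) tend to zero. So the limit in Theorem 2.3 depends only on the distances. For $k=1$ it coincides with the limit for $V=0$ and the GOE.

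Every finite set $h_1,\dots,h_k\in\ell^2$ occurs. To see this, choose bounded traceless diagonal matrices $B_a$ with $N^{-1}\operatorname{Tr}B_aB_b\to\langle h_a,h_b\rangle$, and put
$$R_a=\frac{1+N^{-1/6}B_a}{\|1+N^{-1/6}B_a\|_2},\qquad V_a=-N^{-1/2}R_a^{-1}.$$
Then $\zeta_a=0$, $\|T_a\|\to0$ and $d(V_a,V_b)\to\|h_a-h_b\|$. The limit laws are consistent, so Kolmogorov's extension theorem yields $\mathcal A$. ∎

*Proof of Corollary 2.6.* Let $f$ be bounded and continuous with $\int f\,dF_1=0$, and put $\psi(V,V')=\mathbb E_W[f(\chi_1(V))f(\chi_1(V'))]$. Then
$$\mathbb E\big[\mathbb E(f(\chi_1(V))\mid W)^2\big]=\mathbb E\,\psi(V,V').$$
The results above hold along arbitrary sequences, and hence uniformly on $\{\|T\|,\|T'\|\le\delta_N\}$ for any $\delta_N\to0$. Choose $\delta_N$ so that this event has probability tending to one.

If $d\to\infty$ in probability, Theorems 2.4 and 2.5 give $\mathbb E\psi\to0$ for every $f$. This implies (2.4), since $F_1$ is continuous.

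Conversely, take $f=\arctan-\int\arctan\,dF_1$. For every $K$, Proposition 4.2 and Theorems 2.3 and 2.5 give $\mathbb E\psi\ge c_K\mathbb P(d\le K)-o(1)$. Thus (2.4) forces $\mathbb P(d\le K)\to0$. ∎

*Proof of (2.5).* Adding a scalar to $V$ does not change $R$, so let $V-V'=B$. The spectra of $Q=(\zeta-V)^{-1}$ and $Q'=(\zeta'-V')^{-1}$ lie in $[c,C]$. With $a=\zeta-\zeta'$ we have $Q-Q'=Q(B-a)Q'$, whence
$$d^2\sim N^{-2/3}(\|B\|_2^2+Na^2).$$
Finally, $0=\operatorname{Tr}(Q+Q')(Q-Q')=\operatorname{Tr}Q'(Q+Q')Q(B-a)$ gives $Na^2\le C\|B\|_2^2$. ∎

## 5. Cumulants of the Deformed GOE

In Sections 5–7, $X$ is Gaussian with $\mathbb EX_{ij}X_{lm}=\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl}$.

### 5.1. Expansion in maps

Take $p$ labelled oriented polygons. Glue their sides in pairs, each pair in either direction, so as to form a connected surface. A *map* $\Gamma$ is such a gluing up to rotations of the polygons, and $\operatorname{Aut}\Gamma$ is its stabilizer in the group of rotations. Its *excess* $g$ is the number of edges minus the number of vertices. Euler's formula gives $p\le g+2$. A map is *reduced* if all degrees are at least three.

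Attach to each face $f$ a deformation $V_f$, a point $w_f\in\Sigma$ and a number $t_f>0$. For $g\ge1$ set
$$\mathcal W_g=\sum_{\Gamma}\frac1{|\operatorname{Aut}\Gamma|}\prod_{\text{edges}}\frac1{P_{ff'}}\prod_{\text{vertices}}\operatorname{Tr}\big(S_{f_1}\cdots S_{f_n}\big).\tag{5.1}$$
The sum runs over reduced maps of excess $g$. Here $f,f'$ are the faces on the two sides of an edge, and $f_1,\dots,f_n$ are the faces of the corners at a vertex, in cyclic order. Further, let $\mathcal W_0=-\frac12\log P_{11}$ if $p=1$, $\mathcal W_0=-2\log P_{12}$ if $p=2$, and $\mathcal W_0=0$ if $p\ge3$.

All contours below consist of parts of the rays $\arg w=\pm2\pi/3$, joined by a circular arc through the positive axis, and are oriented upwards.

**Lemma 5.1.** *The joint cumulant of $\operatorname{Tr}e^{t_1\widehat H_1},\dots,\operatorname{Tr}e^{t_p\widehat H_p}$ equals*
$$\mathbf 1_{p=1}\int e^{t_1y}\rho(dy)+\sum_{g\ge0}I_g,\qquad I_g=\int\mathcal W_g\prod_{f=1}^p\frac{t_fe^{t_fw_f}\,dw_f}{2\pi\mathrm i}.\tag{5.2}$$

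*Proof.* We first work with formal power series in the $1/z_f$. With $Q_f=(z_f-V_f)^{-1}$, let
$$L_f=-\operatorname{Tr}\log(1-H_f/z_f)=-\operatorname{Tr}\log(1-V_f/z_f)+\sum_{n\ge1}\frac1n\operatorname{Tr}(Q_fX)^n.$$
Represent $\operatorname{Tr}(Q_fX)^n$ by an $n$-gon with $X$ on the sides and $Q_f$ at the corners. By Wick's formula, the joint cumulant of the random parts of the $L_f$ is the sum over all maps of
$$|\operatorname{Aut}\Gamma|^{-1}\prod_{\text{vertices}}\operatorname{Tr}(Q_{f_1}\cdots Q_{f_n}).$$

Rooted plane trees planted in a corner have a generating series $M$ that solves $M=Q+Q(\operatorname{Tr}M)M$. This is the matrix $M(z)$ of Section 3. Maps that are trees occur only for $p=1$. Together with the deterministic term they give $-\int\log(1-y/z)\rho_{fc}(dy)$.

Every other map is obtained from a unique map without leaves by planting trees in its corners. Summing over the trees replaces $Q_f$ by $M_f$; the symmetry factors agree by the orbit–stabilizer theorem.

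The leafless maps of excess zero are cycles. An $n$-cycle arises from $2n$ gluings of two $n$-gons, or from one gluing of a $2n$-gon. Cycles therefore contribute $-2\log(1-\operatorname{Tr}M_1M_2)$ for $p=2$ and $-\frac12\log(1-\operatorname{Tr}M_1^2)$ for $p=1$. This is $\mathcal W_0$ up to a constant.

A leafless map of positive excess is a subdivision of a unique reduced map. Summing over subdivisions gives a factor $(1-\operatorname{Tr}M_fM_{f'})^{-1}$ for each edge. Each face has as many sides as corners, so the powers of $\sigma_f$ cancel and we obtain (5.1).

Now apply in each variable the substitution $z^{-n}\mapsto s^n/(n-1)!$ with $s=t/\sigma$. It sends $L$ to $\operatorname{Tr}e^{sH}-N$. On series that converge near infinity it acts as $\frac s{2\pi\mathrm i}\oint e^{sz}(\cdot)\,dz$.

The resulting sum over maps and Taylor coefficients converges absolutely. Indeed, it is majorized termwise by the sum with $V_f$ replaced by the scalar $\|V_f\|$, and that sum is at most $\mathbb E\prod_f\operatorname{Tr}e^{s_f(\|V_f\|+X)}<\infty$. We may thus group the terms by excess.

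Outside the convex hull of the support of $\rho_{fc}$, the matrix $M$ is analytic with $\|M\|_2<1$. So the circles can be deformed to the stated contours. Multiplying by $\prod_fe^{-s_fE_f}$ gives (5.2). ∎

### 5.2. Uniform bounds

**Lemma 5.2.** *With $t=\max_ft_f$, we have $|I_0|\le C$ and*
$$|I_g|\le p!\,C^gg^{-g/2}(pt)^{3g/2}\quad(g\ge1),\qquad \int e^{ty}\rho(dy)\le C(t^{-1}+t^{-2}).$$

*Proof.* A reduced map of excess $g$ has at most $3g$ edges. Choose a spanning tree and walk around it. Record a word of length at most $6g$ in three letters, standing for the first side of a tree edge, its second side, and a half-edge outside the tree. The map is determined by this word, a pairing with twists of the $2g+2$ outer half-edges, and the labels and orientations of the faces. There are therefore at most $p!(Cg)^g$ reduced maps.

By (3.5), each edge factor is at most a constant times the product of $\sqrt{u_f/\kappa_f}$ over its two sides. Move these factors to the corners, and put $K_f=\sqrt{u_f/\kappa_f}\,S_f$. By Lemma 3.1,
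$$\|K_f\|_3^3+\|K_f\|\le C(u_f\kappa_f)^{-1/2}\le C\kappa_f^{-3/4}.$$
Let $\kappa=\min_f\kappa_f$. At a vertex of degree $n$, apply Hölder's inequality with three Schatten 3-norms and $n-3$ operator norms. This gives the bound $C^n\kappa^{-3(n-2)/4}$. The numbers $n-2$ sum to $2g$, so each map has weight at most $C^g\kappa^{-3g/2}$.

Take arcs of radius $g/(pt_f)$. Then $t_f\int|e^{t_fw}||dw|\le Ce^{2g/p}$, and the bound on $I_g$ follows because $p\le3g$.

For $g=0$ and $p=2$ we use
$$\partial_{w_1}P_{12}=(\partial U_1)\operatorname{Tr}S_1^2S_2,\qquad \partial_{w_1}\partial_{w_2}P_{12}=-(\partial U_1)(\partial U_2)\operatorname{Tr}S_1^2S_2^2,\qquad \|S\|_4^4\le\frac{C\kappa}{u^3}.$$
With (3.3) and (3.5) these give $|\partial_{w_1}\partial_{w_2}\mathcal W_0|\le C/(\kappa_1\kappa_2)$. In the same way $|\partial_w\mathcal W_0|\le C/\kappa$ for $p=1$. Integrating by parts and taking arcs of radius $1/t_f$ yields $|I_0|\le C$.

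Finally, $\int e^{ty}\rho(dy)=-\frac1{2\pi\mathrm i}\int e^{tw}U(w)\,dw$ by (3.1), and $|U|\le C(1+\kappa)$. ∎

The moment–cumulant relations now give, for even $p$,
$$\sup_{0<t\le t_0}\Big\|\operatorname{Tr}e^{t\widehat H}-\int e^{ty}\rho(dy)\Big\|_{L^p}\le C_{p,t_0},\qquad\big\|\operatorname{Tr}e^{\widehat H/p}\big\|_{L^p}\le Cp^2.\tag{5.3}$$
For the second bound, note that at $t=1/p$ the cumulants of order $n\le p$ of the difference are at most $n!\,C^n$. Its $L^p$ norm is therefore at most $Cp$.

### 5.3. Proof of Proposition 4.1(a) and (b)

Let $\nu_a$ be the probability measure on $[0,1]$ with $\int\phi\,d\nu_a=\operatorname{Tr}T_a^3\phi(T_a)$. By (2.3) it converges weakly. For $w>0$, $U_a(w)$ is the unique positive solution of
$$w=U^2\int\frac{\nu_a(dy)}{1+Uy},\tag{5.4}$$
so it converges. By Vitali's theorem, $U_a$ converges locally uniformly in the interior of $\Sigma$.

Approximate $(1+Uy)^{-1}$ uniformly on $[0,1]$ by polynomials and use Hölder's inequality. This shows that every trace of at least three factors of the form $S_f$ or $T_f$ converges to a limit determined by (2.3). By (3.4) and (3.5), the same holds for $1/P_{ff'}$ and for the derivatives of $\mathcal W_0$. The bounds in the proof of Lemma 5.2 justify dominated convergence. Hence all joint moments of the variables $\operatorname{Tr}e^{t\widehat H_a}$ have limits determined by (2.3).

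Let $(\chi_j^a)$ be a subsequential limit of the array. Since $e^{t\chi_j}\le j^{-2}(\operatorname{Tr}e^{t\widehat H/2})^2$, the bounds (5.3) show that the traces converge to $\sum_je^{t\chi_j^a}$ together with their joint moments. By uniqueness of Laplace transforms, (2.3) determines the moment measures of the limiting point processes. It therefore determines the joint moments of the counts $\mathcal N_a(y)=\#\{j:\chi^a_j>y\}$.

By (5.3), $\|\mathcal N_a(y)\|_{L^p}\le C_yp^2$, so $\sqrt{\mathcal N_a(y)}$ has an exponential moment. Attach independent random signs to finitely many of these square roots. The resulting vector is determined in law by its moments, and these are either zero or moments of the counts. The limit law is thus unique, which proves (a).

For (b), consider a reduced map whose faces carry deformations from both $\mathcal I$ and $\mathcal J$. Some edge separates a face with $a\in\mathcal I$ from a face with $b\in\mathcal J$. If $d_{ab}=\infty$, the factor of this edge tends to zero. Otherwise $\|T_aT_b\|_{3/2}\to0$. The trace at an endpoint of the edge contains $S_a$ and $S_b$ as adjacent factors, so it tends to zero.

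The mixed derivative of $\mathcal W_0$ also tends to zero, because by (3.4) $P_{12}$ tends either to infinity or to a constant. All mixed cumulants thus vanish in the limit, and the uniqueness just proved gives independence. ∎

## 6. Green Function of the Deformed GOE

Let $G(w)=(E+\sigma w-H)^{-1}$, $w_*=1+\mathrm i$ and $G=G(w_*)$. For a real unit vector $x$ put $r_x=\|Rx\|$.

**Lemma 6.1.** *For every $p\ge2$ and all real unit vectors $x,y$,*
$$\|G_{xy}-R_{xy}\|_{L^p}\le C_p\,r_xr_y/\sigma.$$

*Proof.* By orthogonal invariance we may take $V$ diagonal. Let $w=\ell w_*$ with $\ell\ge1$, and $u=U(|w|)$. The identity
$$\frac1{w-y}=\int_0^1e^{-t(w-y)}dt+\frac{e^{y-w}}{w-y}$$
and (5.3) give $\sigma\|\operatorname{Tr}G(w)-m\|_{L^p}\le C_p/\ell$.

Let $J$ be a set of one or two indices. A subscript $J$ denotes the corresponding principal block, and $G^{(J)}$ is the Green function of the complementary minor. Schur's formula reads
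$$\sigma^{-1}G_J(w)=(S_J^{-1}-\mathcal E)^{-1},\qquad\mathcal E=\sigma\big(X_J+\xi^{\mathsf T}G^{(J)}(w)\xi-m\big),\tag{6.1}$$
where $\xi$ has standard Gaussian entries independent of $G^{(J)}$.

Conditionally on $G^{(J)}$, the $L^p$ norm of $\xi^{\mathsf T}G^{(J)}\xi-\operatorname{Tr}G^{(J)}$ is at most $C_p\|G^{(J)}\|_2$. We also have
$$\sigma|\operatorname{Tr}G^{(J)}(w)-\operatorname{Tr}G(w)|\le\frac C\ell,\qquad \|G^{(J)}(w)\|_2^2=\frac{|\operatorname{Im}\operatorname{Tr}G^{(J)}(w)|}{\sigma\ell},\qquad\sigma|\operatorname{Im}m|\le Cu,$$
the first by interlacing. With (3.2) this yields
$$\|\mathcal E\|_{L^p}\le C_p\sqrt{u/\ell}\le C_p.\tag{6.2}$$
Since $\|S\|\le C\ell^{-1/2}$ and $p$ is arbitrary, we obtain $\mathbb P(\|G_J(\ell w_*)\|>C\sigma)\le C_p\ell^{-p}$.

The resolvent identity and $|G|\le C\ell|G(w)|$ show that
$$|G_{xy}-G_{xy}(w)|\le C\sigma\ell^2\|G(w)x\|\|G(w)y\|=C\ell\,|\operatorname{Im}G_{xx}(w)\operatorname{Im}G_{yy}(w)|^{1/2}.$$
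Hence $\|G_J\|\le C\ell\|G_J(\ell w_*)\|$. So $\mathbb P(\|G_J\|>C\sigma\ell)\le C_p\ell^{-p}$ for all $\ell\ge1$, and $\sigma^{-1}G_J$ is bounded in every $L^p$.

Now take $\ell=1$ and $\mathcal F=\mathcal E-U$. Since $S^{-1}=T^{-1}+U$, formula (6.1) gives
$$\sigma^{-1}G_J-T_J=T_J\big(\mathcal F+\mathcal F\sigma^{-1}G_J\mathcal F\big)T_J.$$
This proves the lemma for coordinate vectors.

For general $x,y$, the diagonal entries contribute at most $C_p\sigma^{-1}\sum_i|x_iy_i|R_{ii}^2\le C_pr_xr_y/\sigma$. The law of $G$ is invariant under conjugation by diagonal sign matrices. By Bonami's inequality for quadratic forms in random signs, the off-diagonal entries contribute at most
$$C_p\Big(\sum_{i\ne j}x_i^2y_j^2\|G_{ij}\|_{L^p}^2\Big)^{1/2}\le C_pr_xr_y/\sigma.\qquad∎$$

Summing over an orthonormal basis gives
$$\mathbb E\sum_j(1+\chi_j^2)^{-1}\le C\sigma\,\mathbb E|\operatorname{Im}\operatorname{Tr}G|\le C.\tag{6.3}$$

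**Lemma 6.2.** *For $\delta,\epsilon>0$ there is $K$ with the following property. If $v$ is a unit eigenvector of $T$ with eigenvalue at least $\delta$, then $\big(\mathbf 1(\widehat H\ge-K)\big)_{vv}\ge c\sigma^2$ with probability at least $1-\epsilon$.*

*Proof.* Let $\pi$ be $\sigma^{-2}$ times the spectral measure of $\widehat H$ at $v$. For $w=\ell w_*$ let
$$h=\sigma^{-1}G_{vv}(w)=\int(w-y)^{-1}\pi(dy).$$
By (6.1) and (6.2), $hU\to1$ in probability as $\ell\to\infty$, uniformly in $N$ and $V$. Equation (5.4) shows that $\frac12\arg w\le\arg U\le\arg w$.

Hence, using also (5.3), for $\ell$ large we have with probability at least $1-\epsilon$
$$-\operatorname{Im}h\ge|h|/3,\qquad|h|\ge c/\ell,\qquad\chi_1\le\ell.$$
On this event, the points $y<-5\ell$ contribute at most $\frac16\operatorname{Re}h$ to $-\operatorname{Im}h$. The other points contribute at most $\pi([-5\ell,\infty))/\ell$. Thus $\pi([-5\ell,\infty))\ge c$. ∎

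*Proof of Proposition 4.1(c).* We have $\|T_a\|^4\le\operatorname{Tr}T_a^4\le\|T_a\|$. So under (2.3), $\|T_a\|$ either tends to zero or is bounded below. In the first case, part (a) shows that $\chi_1(V_a)$ has the same limit as for $V=0$, namely $F_1$. In the second case, Lemma 6.2 gives tightness from below and (5.3) gives tightness from above. ∎

## 7. Proof of Proposition 4.2

Let $X'=sX+\sqrt{1-s^2}\,\widetilde X$, where $\widetilde X$ is an independent copy of $X$ and $0\le s\le1$. In this section $\widehat H$ and $\widehat H'$ are built from $V+X$ and $V'+X'$. Their unit eigenvectors are $\psi_j$ and $\psi_j'$. Gaussian integration by parts gives
$$\operatorname{Cov}_s\big(\Phi(X),\Psi(X')\big)=2\int_0^s\mathbb E_r\operatorname{Tr}\big(\nabla\Phi(X)\nabla\Psi(X')\big)\,dr.\tag{7.1}$$
The covariance in the proposition therefore equals
$$\frac2{\sigma\sigma'}\int_0^1\mathbb E_s\frac{(\psi_1\cdot\psi_1')^2}{(1+\chi_1^2)(1+\chi_1'^2)}\,ds\ge0.\tag{7.2}$$

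Assume now that $q\ge c$. It suffices to bound (7.2) from below along a subsequence on which (2.3) holds, and constants may depend on this subsequence. The distance $d$ is bounded and $\|TT'\|_{3/2}\ge c$. Since $|\sigma-\sigma'|\le d\sqrt{\sigma\sigma'}$, we have $\sigma\sim\sigma'$.

### 7.1. Correlation of exponential traces

Write $s=(1+\theta\sigma\sigma')^{-1}$ and $\mathcal C_t(\theta)=\operatorname{Cov}_s(\operatorname{Tr}e^{t\widehat H},\operatorname{Tr}e^{t\widehat H'})$.

**Lemma 7.1.** *There are $t>0$ and $0<\theta_1<\theta_2$ such that $\mathcal C_t(\theta_1)-\mathcal C_t(\theta_2)\ge c$ for large $N$.*

*Proof.* In the proof of Lemma 5.1, each edge between the two faces now carries a factor $s$. So (5.2) holds with $P_{12}$ replaced by $\theta+P_{12}$. By (3.5), Lemma 5.2 remains valid. Moreover, $|P_{12}|\le C(1+\kappa_1+\kappa_2)$ and
$$\frac1{|\theta+P_{12}|}\le\frac1\theta,\qquad\Big|\frac1{\theta+P_{12}}-\frac1\theta\Big|\le\frac{|P_{12}|}{\theta^2},\qquad\Big|\log\Big(1+\frac{P_{12}}\theta\Big)-\frac{P_{12}}\theta\Big|\le\frac{|P_{12}|^2}{\theta^2}.$$
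Every map has an edge between the two faces. Using these bounds in place of (3.5) on one or two such edges costs a fixed polynomial in $\kappa_1,\kappa_2$, which does not affect summability. Hence, uniformly in $N$,
$$\mathcal C_t(\theta)=\frac{a_t}\theta+O_t(\theta^{-2}),\qquad a_t=\frac{2t^2}{(\sigma\sigma')^2}\operatorname{Tr}\big(\mathbb Ee^{t\widehat H}\,\mathbb Ee^{t\widehat H'}\big)=O_t(1).\tag{7.3}$$
The formula for $a_t$ follows by letting $s\to0$ in (7.1) at fixed $N$. By (7.3), it is enough to find $t$ and $\theta_1>0$ with $\liminf\mathcal C_t(\theta_1)>0$.

*Case 1: $\lim\operatorname{Tr}T^2T'^2>0$.* Let $\Pi,\Pi'$ be the spectral projections of $T,T'$ on $[\delta,1]$. Since $\operatorname{Tr}T^2T'^2\le\operatorname{Tr}\Pi\Pi'+2\sqrt\delta$, we have $\operatorname{Tr}\Pi\Pi'\ge c$ for some small $\delta$. By sign symmetry, $\mathbb Ee^{\widehat H}$ is diagonal in an eigenbasis of $V$. Lemma 6.2 then gives $\mathbb Ee^{\widehat H}\ge c\sigma^2\Pi$, and likewise for $\widehat H'$. So $a_1\ge c$, and we take $t=1$ and $\theta_1$ large.

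*Case 2: $\|TT'\|_2\to0$.* Hölder's inequality gives
$$\|TT'\|_{3/2}^2\le\|TT'^{1/2}\|_2^2\,\|T'^{1/2}\|_6^2=\operatorname{Tr}T^2T'.$$
Thus $\alpha=\lim\operatorname{Tr}T^2T'$ is positive, and so is $\alpha'=\lim\operatorname{Tr}TT'^2$. A trace containing $TT'$ and two further factors bounded in $\|\cdot\|_3$ tends to zero. Therefore (3.4) gives
$$P_{12}\to\tfrac12d^2+\alpha U(w_1)+\alpha'U'(w_2),$$
where $d,U,U'$ now denote limits as $N\to\infty$.

For every $\delta>0$,
$$\operatorname{Tr}T^2T'\le\nu([0,\delta])^{2/3}+\delta^{-1}\|TT'\|_2.$$
So the limit of $\nu$ has an atom at zero, and the same holds for $\nu'$. By (5.4), $\alpha U(w)/\sqrt w\to b$ and $\alpha'U'(w)/\sqrt w\to b'$ as $w\to\infty$, for some $b,b'>0$.

Take $\theta_1=1$. Integrate by parts in $I_0$ and rescale $w_f$ by $1/t$. By dominated convergence,
$$\lim_{t\to0}\lim_{N\to\infty}I_0=\frac1{(2\pi\mathrm i)^2}\iint\frac{bb'\,e^{w_1+w_2}\,dw_1dw_2}{2\sqrt{w_1}\sqrt{w_2}\,(b\sqrt{w_1}+b'\sqrt{w_2})^2}=\frac{bb'}{\pi(b^2+b'^2)}>0.$$
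To evaluate the integral, write $y^{-2}=\int_0^\infty le^{-ly}dl$ and use
$$\frac1{2\pi\mathrm i}\int e^{w-l\sqrt w}w^{-1/2}dw=\pi^{-1/2}e^{-l^2/4}.$$
The terms with $g\ge1$ sum to $O(t^{3/2})$, so a small $t$ suffices. ∎

### 7.2. Exchanging two eigenvectors

For $K\ge1$ define the event
$$\Omega_j=\Big\{\chi_1\le K,\quad\chi_j\ge-K,\quad\sum_l(1+\chi_l^2)^{-1}\le K\Big\}.$$
It is empty unless $j\le K(1+K^2)$.

**Lemma 7.2.** *Let $(\chi_l,\psi_l)$ be the ordered eigenpairs of $A+\varsigma X$, where $A$ is any deterministic symmetric matrix and $\varsigma\ge\varsigma_0>0$. For every $\epsilon>0$ there is $C=C(\epsilon,K,\varsigma_0)$ such that, for all $j$ and all unit vectors $y$,*
$$\mathbb E\,\mathbf 1_{\Omega_j}(\psi_j\cdot y)^2\le\epsilon+C\,\mathbb E\,\mathbf 1_{\Omega_j}(\psi_1\cdot y)^2.$$

*Proof.* Let $j\ge2$ and $a_l=\psi_l\cdot A\psi_l/(2\varsigma^2)$. With respect to Lebesgue measure times Haar measure, the eigenpairs have density proportional to
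$$\prod_{l<n}|\chi_l-\chi_n|\,\exp\sum_l\Big(a_l\chi_l-\frac{\chi_l^2}{4\varsigma^2}\Big).$$
Exchanging $\psi_1$ and $\psi_j$ preserves the reference measure and $\Omega_j$. On $\Omega_j\cap\{a_1-a_j\le L\}$ it multiplies the density by at least $e^{-2KL}$. It remains to show that $\mathcal B=\Omega_j\cap\{a_1-a_j>L\}$ has probability at most $Ce^{-L}$.

For $r\in[1,2]$, replace $(\chi_1,\chi_j)$ by $(\chi_1+r,\chi_j-r)$ and reorder the eigenpairs. This transformation preserves the reference measure locally. On $\mathcal B$ it is at most $C$-to-one, because at most $C$ eigenvalues exceed $-K-2$. Let $D_r$ be the ratio of the new density to the old one. Then $\mathbb E\mathbf 1_{\mathcal B}D_r\le C$.

On $\mathcal B$, the exponential factor contributes at least $ce^L$ to $D_r$, and the pair $(1,j)$ contributes at least one. Each $l\ne1,j$ contributes
$$\frac{(\chi_1+r-\chi_l)\,|\chi_j-r-\chi_l|}{(\chi_1-\chi_l)\,|\chi_j-\chi_l|}.$$
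If $\chi_l$ is below a sufficiently negative constant, this is at least $1-C\chi_l^{-2}\ge1/2$, and the product of these factors is at least $c$. For each of the boundedly many remaining $l$ it is at least $c|\chi_j-r-\chi_l|$.

The modulus of a monic polynomial of bounded degree has integral at least $c$ over $[1,2]$. Hence $\int_1^2D_r\,dr\ge ce^L$ on $\mathcal B$, which gives $\mathbb P(\mathcal B)\le Ce^{-L}$. ∎

### 7.3. Conclusion of the proof

Choose $s$ uniformly at random in the interval corresponding to $\theta\in[\theta_1,\theta_2]$. This interval has length comparable to $\sigma\sigma'$, and on it $1-s^2\ge c\max(\sigma,\sigma')^2$. By Lemma 7.1 and (7.1),
$$\mathbb E\sum_{j,l}e^{t\chi_j+t\chi_l'}(\psi_j\cdot\psi_l')^2\ge c.$$
The terms with $\chi_j<-K$ sum to at most $e^{-tK/2}\operatorname{Tr}e^{t\widehat H/2}\operatorname{Tr}e^{t\widehat H'}$, and similarly for $\chi'_l<-K$. Using (5.3), (6.3) and Cauchy–Schwarz, we can therefore fix $K$ so that the lower bound survives the insertion of $\mathbf 1_{\Omega_j}\mathbf 1_{\Omega_l'}$.

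Boundedly many terms remain, so for some $j,l$,
$$\mathbb E\,\mathbf 1_{\Omega_j}\mathbf 1_{\Omega_l'}(\psi_j\cdot\psi_l')^2\ge c.$$
Apply Lemma 7.2 with small $\epsilon$ to $\widehat H$, conditionally on $(s,X')$ and with $y=\psi'_l$. Then apply it to $\widehat H'$, conditionally on $(s,X)$ and with $y=\psi_1$. We obtain $\mathbb E\mathbf 1_{\Omega_j}\mathbf 1_{\Omega_l'}(\psi_1\cdot\psi_1')^2\ge c$. On this event $|\chi_1|,|\chi_1'|\le K$, so (7.2) is bounded below. ∎

## 8. Proof of Proposition 4.3

Let $\sigma_*=\max_a\sigma_a$, which tends to zero. For $e=(i,j)$ with $i\le j$, let $\partial_e$ be the derivative in $X_{ij}=X_{ji}$, and let $\Delta=\partial_eX$. Let $\beta_{ij}$ be the third moment of the given entry $X_{ij}$ for $i\ne j$, and put $\beta_{ii}=0$.

### 8.1. The cutoff

Fix one deformation and omit its index. The symmetric matrix $B_{ij}=\beta_{ij}R_{ii}R_{jj}$ satisfies $\|B\|_2\le C$. Let $I$ be the family of $2N$ unit vectors formed by the standard basis and an orthonormal eigenbasis of $B$. By Jensen's inequality, $r=(r_x)_{x\in I}$ satisfies $\|r\|_2\le C$ and $\|r\|_3\le C\sigma$.

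With $G=G(w_*)$ and $x,y\in I$, define
$$Y_{xy}=\frac{G_{xy}-R_{xy}}{\sqrt{r_xr_y}},\qquad \eta_x=-\operatorname{Im}Y_{xx}=\frac{\sigma\|Gx\|^2}{r_x},\qquad Z_0=-\sigma\operatorname{Im}\operatorname{Tr}G=\sigma^2\|G\|_2^2.$$
Let $\Lambda$ be the sum over the $k$ deformations of
$$\sum_{x,y}|Y_{xy}|^6+\sum_x\big(|Y_{xx}|^4+\eta_x^3\big)+Z_0.$$
For the GOE, Lemma 6.1 gives $\|Y_{xy}\|_{L^p}\le C_p\sqrt{r_xr_y}/\sigma$. Together with (6.3), this yields $\mathbb E\Lambda\le C$.

Put $\Phi=F\cdot\Theta(\Lambda-L)$. We prove that, for fixed $L$, the expectations of $\Phi$ in the two ensembles differ by $o(1)$. The case $F=1$ then shows that removing the cutoff costs at most $C/L+o(1)$ in both ensembles, and the proposition follows.

From now on constants may depend on $L$. All derivative estimates are deterministic and are made on $\{\Lambda\le L+1\}$, outside of which $\Phi$ vanishes.

We regard $\Phi$ as a function of real coordinates $Z_\alpha$. For each deformation these form three blocks:

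- the real and imaginary parts of $(Y_{xy})$, with the $\ell^6$ norm;
- a second copy of those of $(Y_{xx})$, used in the middle term of $\Lambda$, with the $\ell^3$ norm;
- the two numbers $Z_0$ and $\operatorname{Tr}f(\widehat H)$.

Let $\|\cdot\|_*$ be the sum of the norms of all blocks. Hölder's inequality for the polynomial $\Lambda$ and the chain rule give, for $1\le n\le5$ and arbitrary arrays $z^{(l)}$,
$$\sum_{\alpha_1,\dots,\alpha_n}|\partial_{\alpha_1}\cdots\partial_{\alpha_n}\Phi|\prod_{l=1}^n|z^{(l)}_{\alpha_l}|\le C\prod_{l=1}^n\|z^{(l)}\|_*.\tag{8.1}$$

### 8.2. Derivatives of the coordinates

Put $h_x=\sigma\|Gx\|=\sqrt{\sigma r_x\eta_x}$. The cutoff gives $\|h\|_2\le C$ and $\|h\|_3\le C\sigma$.

For $1\le n\le5$, the derivative $\partial_e^nZ_\alpha$ is obtained by linear operations independent of $e$ from terms
$$\operatorname{Tr}(A\Delta G_1\Delta\cdots G_{n-1}\Delta).\tag{8.2}$$
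For $Y_{xy}$ we have $A=Gyx^{\mathsf T}G/\sqrt{r_xr_y}$ and $G_l=G$. For $Z_0$ we have $A=\sigma G^2$ and $G_l=G$.

For $\operatorname{Tr}f(\widehat H)$, apply the Helffer–Sjöstrand formula to $(w_*-y)f'(y)$. It gives
$$\sigma^{-1}f'(\widehat H)=\int\sigma G(w)G\,\phi(w)\,d^2w,$$
where $\phi$ has compact support and is $O(|\operatorname{Im}w|^{10})$. In this case $A=\sigma G(w)G$ and $G_l\in\{G,G(w)\}$. We have $|G(w)|\le C|G|/|\operatorname{Im}w|$. The negative powers of $|\operatorname{Im}w|$ are absorbed by $\phi$, and we omit them below. In particular,
$$|G_{xy}(w)-G_{xy}|\le Ch_xh_y/\sigma=C\sqrt{r_xr_y\eta_x\eta_y}.$$

In all cases, therefore,
$$|(G_l)_{xy}|\le C\sqrt{r_xr_y},\qquad\|G_lx\|\le\frac{Ch_x}\sigma,\qquad\sum_x\frac{|(G_l)_{xx}-R_{xx}|^4}{r_x^4}\le C.\tag{8.3}$$

**Lemma 8.1.** *There are weights $c_\alpha>0$ with $\|(c_\alpha)\|_*\le C$, and for each $\alpha$ a vector $b\ge r+h$ indexed by $I$, such that*
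$$|A_{vv'}|\le Cc_\alpha\frac{b_vb_{v'}}\sigma\quad(v,v'\in I),\qquad\|b\|_2\le C,\qquad\|b\|_3\le C\sigma.\tag{8.4}$$
*Moreover, let $\epsilon_e$ be the maximum of $\sqrt{r_ir_j}$ over the $k$ deformations. Then*
$$|\partial_e^n\Phi|\le C\epsilon_e^n\qquad(1\le n\le5).\tag{8.5}$$

*Proof.* For the two traces, (8.4) holds with $c_\alpha=1$ and $b=r+h$. For $Y_{xy}$ put
$$c_x=\sqrt{r_x/\sigma}+\sqrt{\eta_x}+\Big(\sum_v|Y_{xv}|^6\Big)^{1/6},\qquad b^x_v=\frac{\sqrt\sigma\,|G_{xv}|}{c_x\sqrt{r_x}}.$$
Then $\sum_xc_x^6\le C$ and $\|b^x\|_2^2=2\eta_x/c_x^2\le2$. Also
$$b_v^x\le\sigma\frac{|R_{xv}|}{r_x}+\sqrt{\sigma r_v}\,\frac{|Y_{xv}|}{c_x},$$
so $\|b^x\|_3\le C\sigma$ by Hölder's inequality. Take $c_\alpha=c_xc_y$ and $b=r+h+b^x+b^y$.

For (8.5), note that by (8.3) the term (8.2) is at most
$$C(r_ir_j)^{n/2}\max_{v,v'\in\{i,j\}}\frac{|A_{vv'}|}{\sqrt{r_vr_{v'}}}.$$
For the traces, the last quotient is at most $C\sqrt{\eta_v\eta_{v'}}\le C$. For $Y_{xy}$ it equals $|\widehat G_{yv}\widehat G_{xv'}|$, where $\widehat G_{xv}=G_{xv}/\sqrt{r_xr_v}$. Since $|R_{xv}|\le\min(r_x,r_v)$,
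$$\sum_x|\widehat G_{xv}|^6\le C\Lambda+C\sum_xR_{xv}^2/r_v^2\le C.$$
Thus $\|\partial_e^nZ\|_*\le C\epsilon_e^n$, and (8.1) gives (8.5). ∎

### 8.3. Interpolation

Let $X^t$ have independent entries, each with the given law with probability $t$ and with the Gaussian law otherwise. Then $\frac d{dt}\mathbb E\Phi(X^t)$ is the sum over $e$ of the difference between the expectations under the two laws of $X_e$.

Let $\varphi(y)$ be the value of $\Phi$ when the entry $e$ is set to $y$. For $i<j$, (8.5) bounds the error in the Taylor expansion of $\varphi$ to order four by $C\epsilon_e^4y^4\min(1,\epsilon_e|y|)$. Since $\epsilon_e\le\sigma_*$, uniform integrability shows that its expectation is $o(\epsilon_e^4)$, uniformly in $e$. The terms of order at most two agree for the two laws. Since $X_e^t$ is centered, (8.5) also gives
$$\mathbb E\varphi^{(n)}(X^t_e)=\mathbb E\varphi^{(n)}(0)+O(\epsilon_e^5)\qquad(n=3,4).$$
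For $i=j$ we expand to order two in the same way, with error $o(\epsilon_e^2)$.

Because $\sum_{i<j}\epsilon_e^4+\sum_{i=j}\epsilon_e^2\le2k$, we obtain
$$\Big|\frac d{dt}\mathbb E\Phi(X^t)\Big|\le C\sup_X\Big(\Big|\sum_{i<j}\beta_{ij}\partial_e^3\Phi\Big|+\sum_{i<j}|\partial_e^4\Phi|+\sum_{i=j}|\partial_e^2\Phi|\Big)+o(1).\tag{8.6}$$

We show that the supremum is $O(\sqrt{\sigma_*})$. By the chain rule, (8.1) and $\|(c_\alpha)\|_*\le C$, it suffices to prove this with $\partial_e^n\Phi$ replaced by
$$\prod_l\frac{\partial_e^{n_l}Z_{\alpha_l}}{c_{\alpha_l}},\qquad\sum_ln_l=n,$$
uniformly in the $\alpha_l$. We write $Z$ for $Z_\alpha/c_\alpha$ and normalize $A$ accordingly. From (8.3) and (8.4),
$$|\partial_eZ|\le C\frac{b_ib_j}\sigma,\qquad|\partial_e^nZ|\le C(b_ib_j)^{n/2}\,\frac{b_i+b_j}\sigma.\tag{8.7}$$

*Fourth order and diagonal terms.* Since $b_i\le C\sigma$, for $n\le4$ we have
$$\sum_{i<j}|\partial_e^nZ|^{4/n}\le C\sigma^{-1}\sum_{i,j}b_i^3b_j^2\le C\sigma^2.$$
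Likewise $\sum_{i=j}|\partial_e^nZ|^{2/n}\le C\sigma^2$ for $n\le2$. By Hölder's inequality, the last two sums in (8.6) are $O(\sigma_*^2)$.

*Third order terms with several factors.* Products of three first derivatives are controlled by $\sum_e|\partial_eZ|^3\le C\sigma^3$. For two coordinates $Z,Z'$, possibly belonging to different deformations,
$$\sum_e|\partial_eZ||\partial_e^2Z'|\le\frac C{\sigma\sigma'}\|b\|_3\|b'\|_3^2\|b\|_2\|b'\|_2\le C\sigma'.$$

*Third derivative of one coordinate.* Up to exchanging $i$ with $j$ and $G_1$ with $G_2$, the term (8.2) with $n=3$ consists of the products
$$A_{ii}(G_1)_{jj}(G_2)_{ij},\qquad A_{ij}(G_1)_{ij}(G_2)_{ij},\qquad A_{ij}(G_1)_{ii}(G_2)_{jj}.$$
For the first, Cauchy–Schwarz in $j$ and (8.3) bound the sum of absolute values by $C\sigma^{-2}\sum_ib_i^2h_i\le C\sigma$. For the second, the inequality $2b_ib_j\le b_i^2+b_j^2$ and (8.3) give the bound $C\sigma^{-3}\sum_ib_i^2h_i^2\le C\sigma$.

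In the third product, replace the two diagonal Green function entries by $R_{ii}$ and $R_{jj}$. By (8.3) and Hölder's inequality with exponents $3$, $12/5$ and $4$, the total error is at most
$$C\sigma^{-1}\|b\|_3\|r\|_{12/5}\|b\|_2\|r\|_2\le C\sqrt\sigma,$$
where we used $\|r\|_{12/5}^2\le\|r\|_2\|r\|_3$. The remaining sum is
$$\sum_{i,j}\beta_{ij}A_{ij}R_{ii}R_{jj}=\operatorname{Tr}AB.$$
Evaluate this trace in the eigenbasis of $B$, which is part of $I$. By (8.4),
$$|\operatorname{Tr}AB|\le C\sigma^{-1}\|B\|_2\|b\|_4^2\le C\sigma.$$

The right side of (8.6) is therefore $o(1)$, uniformly in $t$. Integrating over $t\in[0,1]$ completes the proof. ∎
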